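\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\M}{\mathcal M}
\newcommand{\MB}{\mathcal M_{\mathrm B}}
\newcommand{\MD}{\mathcal M_{\mathrm{Dol}}}
\newcommand{\Man}{\mathcal M^{\mathrm{an}}}
\newcommand{\Mhyb}{\mathcal M^{\mathrm{hyb}}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\bb}{\mathbf b}
\newcommand{\mm}{\mathbf m}
\newcommand{\re}{\operatorname{Re}}
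\newcommand{\id}{\operatorname{id}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\per}{\operatorname{per}}

\title{\textsc{Wild non-abelian Hodge theory at infinity and the Geometric P=W conjecture, arbitrary rank and irregular type}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Geometric P=W conjecture for generic wild character varieties of $\operatorname{GL}(n,\C)$, with no restriction on the rank, the genus or the irregular types. We construct log Calabi--Yau compactifications of these varieties and identify the cone over the dual complex with the Hitchin base. We use uniform estimates for harmonic metrics at irregular poles to pass to a non-archimedean WKB limit. We control the fibers of the limiting Hitchin map through the leading term of the symplectic form.
\end{abstract}

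\section{Introduction and statement of the main result}

Two moduli spaces are attached to a compact Riemann surface with prescribed singularities at finitely many points. The Dolbeault space $\MD$ parameterizes meromorphic Higgs bundles of rank $n$, and carries the Hitchin map $H\colon\MD\to\cH$. The Betti space $\MB$, or wild character variety, parameterizes monodromy and Stokes data. The non-abelian Hodge and Riemann--Hilbert correspondences give a transcendental diffeomorphism $\psi\colon\MD\to\MB$, and we study it at infinity. Eper and Szab\'o~\cite{ES} did so in rank $3$ on the sphere with three logarithmic points. Here the rank and the genus are arbitrary, and so are the irregular types: the poles may have any order, their leading terms may have repeated eigenvalues, and the exponents may be ramified.

\begin{theorem}\label{thm:main}
The Geometric P=W conjecture holds for all wild character varieties of $\operatorname{GL}(n,\C)$ with semisimple formal monodromy and generic parameters. If the multiplicities of the eigenvalues are coprime, it holds for all eigenvalues and all weights, once the Betti space is made smooth by a perturbation of its stability condition.
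\end{theorem}

The precise statement is Theorem~\ref{thm:precise}. It contains \cite[Theorem~1.1]{ES}, see Example~\ref{ex:E6}. The proof also describes the boundary.

\begin{theorem}\label{thm:secondary}
Each of these smooth Betti spaces, of dimension $d>0$, has a projective dlt compactification whose log canonical divisor is trivial. The cone over its dual complex is homeomorphic to the Hitchin base, hence to $\R^d$. In particular, the dual boundary complex has the homotopy type of $S^{d-1}$.
\end{theorem}

One origin of the question is the Hitchin WKB problem of Katzarkov, Noll, Pandit and Simpson~\cite{KNPS}, on the growth of parallel transport as the Higgs field becomes large. Mochizuki~\cite{Moc16} solved it along non-critical paths. The other origin is the cohomological P=W conjecture of de Cataldo, Hausel and Migliorini~\cite{CHM}. Its geometric version \cite{KNPS,Sim16} asks for a homotopy commutative square
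\begin{equation}\label{diagram}
\begin{tikzcd}
\MD\setminus H^{-1}(B_R(0))\arrow{r}{\psi}\arrow[swap]{d}{H}&\MB\setminus\psi(H^{-1}(B_R(0)))\arrow{d}{S}\\
\cH\setminus B_R(0)\arrow{r}{\simeq}&|\cD|
\end{tikzcd}
\end{equation}
for $R\gg1$. Here $\cD$ is the dual complex of a normal crossing compactifying divisor of $\MB$, the map $S$ is Simpson's map (Section~\ref{sec:hybrid}), and the bottom arrow is a homotopy equivalence.

For tame singularities much is known. The homotopy type of $\cD$ was found by Simpson~\cite{Sim16} in rank $2$ on the sphere, and by Su~\cite{Su23} for generic classes one of which is regular. The square~\eqref{diagram} was obtained by Mauri, Mazzon and Stevenson~\cite{MMS} in genus one and by Eper and Szab\'o in the case above. Recently Huang and Su~\cite{HS1,HS2} proved the conjecture on closed curves, and on punctured curves with generic tame monodromy, the paper \cite{HS1} treating all reductive groups in a corrected form. That paper is the closest earlier work. It does not treat irregular singularities, nor non-generic eigenvalues. In the irregular case, the square was established for the Painlev\'e surfaces by Szab\'o~\cite{Sz21} and N\'emethi--Szab\'o~\cite{NS}. Su~\cite{Su21} found the homotopy type of $\cD$ for a class of spaces with one irregular point on the sphere.

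As in \cite{HS1}, we extend the Hitchin map to a space of valuations and show that it is a homeomorphism on a skeleton. This is a higher rank form of the theorems of Hubbard--Masur~\cite{HM} and Gupta--Wolf~\cite{GW}. Irregular poles bring a new difficulty. When the Higgs field grows and its polar part stays fixed, branch points of the spectral curve run into the poles at several different rates. We avoid this by rescaling the irregular type as well. That leaves $\MB$ unchanged and moves $H$ by a proper homotopy. The limit is a family of non-archimedean norms, in the spirit of \cite{KNPS}. Two further arguments handle all spectral curves, however singular. A computation of the symplectic form with derivations of a Hahn field shows that the fibers on the skeleton are countable. A maximum principle on the hyperk\"ahler manifold then gives both the log Calabi--Yau property and injectivity. Over regular values, related comparisons of periods with valuations appear in \cite{HS1,HS2}.

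We do not treat non-semisimple formal monodromy, other structure groups, or those divisible multiplicities for which no choice of weights is generic.

Section~\ref{sec:prep} fixes notation and lists the results we quote. Section~\ref{sec:Betti} describes the Betti space. Section~\ref{sec:Dol} proves the uniform estimates and determines the Hitchin base. Section~\ref{sec:RH} studies the WKB limit. Section~\ref{sec:proof} proves both theorems.

\section{Preparatory material}\label{sec:prep}

\subsection{Basic notations, definitions and results}

Let $X$ be a compact connected Riemann surface, $D\subset X$ a nonempty finite set, and $X^\circ=X\setminus D$. Fix a coordinate $z$ at each $P\in D$. The formal data are indexed by a finite set $I=\bigsqcup_P I_P$. Each $i\in I_P$ carries
\begin{itemize}
\item a polynomial $q_i$ in $z^{-1/r_i}$ without constant term, with $r_i$ minimal, taken up to Galois conjugacy;
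\item a multiplicity $m_i\geq1$ and an eigenvalue $c_i\in\C^\times$.
\end{itemize}
The pairs $(q_i,c_i)$, $i\in I_P$, are distinct, and $\sum_{i\in I_P}r_im_i=n$. The tame case is $q_i=0$. A \emph{weight} is a vector $\bb\in\R^I$ with $\sum r_im_ib_i=0$.

Let $V^0_i$ be the direct image under $z^{1/r_i}\mapsto z$ of the rank $m_i$ local system on the punctured disc with monodromy $c_i\cdot\id$. Put $V^0=\bigoplus_{i\in I_P}V^0_i$. On a sector, $V^0=\bigoplus V^0_\nu$, where $\nu=(i,q)$ and $q$ is a branch of $q_i$. We write $q_\nu,b_\nu$, and so on, for the data of $\nu$, and $V^0_q$ for the sum of the $V_\nu^0$ with $q_\nu=q$. In a given direction, $q'<q$ means that the leading term of $q'-q$ has negative real part. A direction in which two distinct exponents are incomparable is a \emph{Stokes direction}. An endomorphism is \emph{decaying} if it maps each $V^0_q$ into $\bigoplus_{q'<q}V^0_{q'}$.

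A \emph{Stokes local system} over a field $K\supset\C$ is a local system $V$ on $X^\circ$ with \emph{splittings} $\sigma\colon V^0\otimes K\to V$ near each direction at each puncture. Any two splittings differ by the identity plus a decaying endomorphism. Isomorphisms are only required to preserve the Stokes filtrations $F_q=\sigma(\bigoplus_{q'\leq q}V^0_{q'})$. A subobject $W$ has multiplicities $0\leq m_i'\leq m_i$, which satisfy
\begin{equation}\label{eq:sub}
\sum_{i\in I_P}r_im'_i\ \text{ is independent of }P,\qquad \prod_{i\in I}\bigl((-1)^{r_i-1}c_i\bigr)^{m_i'}=1.
\end{equation}
Put $\deg W=\sum r_im_i'b_i$. We call $V$ stable (semistable) if $\deg W<0$ ($\leq0$) for all proper nonzero $W$. Geometric invariant theory gives a moduli space $\MB(\bb)$ of polystable objects. It is projective over the affine variety $\MB(0)$, and its stable locus is smooth, symplectic and of pure dimension \cite{Boa,BY,HSun}.

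For $0<t\leq1$ put
\[
\gamma_i=-\frac{\log|c_i|}{2\pi r_i},\qquad \rho_i=b_i+\sqrt{-1}\,t\gamma_i .
\]
The \emph{model metric} $k$ on $V^0$ makes the $V^0_\nu$ orthogonal. On $V_\nu^0$ it is a constant norm multiplied by $\exp\bigl(t^{-1}\re(q_\nu+\rho_\nu\log z)\bigr)$. It is single-valued and harmonic. The parameter $t$ rescales the irregular types and the weights, and does not affect $\MB(\bb)$.

\begin{theorem}[\cite{Sim90,Sab,BB,Moc11}]\label{thm:NAH}
Let $V$ be a complex Stokes local system.
\begin{enumerate}
\item $V$ is polystable if and only if it has a harmonic metric $h$ that is mutually bounded with $k$ near every direction. This metric is unique up to automorphisms.
\item Let $\theta$ be its Higgs field and $\Phi=-2t\theta=t\,h^{-1}\partial h$. Near a puncture, the eigenvalues of $\Phi$ have the form $dq_\nu+O(dz/z)$. The spectral projections $\pi_q$ belonging to the different $q$ are bounded, and $\Phi-\sum dq\,\pi_q=O(dz/z)$.
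\item This gives a diffeomorphism $\psi$ to the stable locus of $\MB(\bb)$ from the moduli space $\MD$ of stable parabolic Higgs bundles of degree $0$ with irregular parts $dq_i$, scalar graded residues $\rho_i$, and parabolic weights determined by $\arg c_i$. The complex structures of the two spaces are the structures $\mathsf I$ and $\mathsf J$ of a hyperk\"ahler metric, with $\mathsf I$ on the Dolbeault side.
\end{enumerate}
\end{theorem}

\begin{remark}
The hyperk\"ahler metric is constructed in \cite{BB} for unramified exponents. The general case follows by equivariance. Take a cyclic cover of degree divisible by all $r_i$, totally ramified over $D$ and over at least one other point. Its part over $X^\circ$ has fundamental group surjecting onto $\pi_1(X^\circ)$, so pull-back is fully faithful and preserves stability. Our space is then a union of components of the fixed locus of the deck group, which is a hyperk\"ahler submanifold.
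\end{remark}

The characteristic polynomial of $\Phi$ lies in a fixed finite-dimensional space $\mathcal B=\bigoplus_{j=1}^nH^0(X,K_X(ND)^{\otimes j})$. We denote it by $H_{t,\bb}(V)$. Thus $H_{1,\bb}$ is the Hitchin map, transported to the Betti space by $\psi$.

\subsection{Choice of parameters}

The parameters are \emph{generic} if no solution $\mm'\neq0,\mm$ of~\eqref{eq:sub} has degree $0$. For generic eigenvalues there are no such solutions at all, so every weight is generic and $\MB(\bb)$ is the usual affine wild character variety. If $\gcd(m_i)=1$, then for any eigenvalues the weights outside finitely many hyperplanes are generic.

A \emph{chamber} $\cC$ is a connected component of the set of generic weights. All $\bb\in\cC$ give the same smooth variety $\M$. For $\bb\in\overline\cC$, taking the associated polystable object gives a projective morphism $\M\to\MB(\bb)$, which is an isomorphism over the stable locus. We regard $H_{t,\bb}$ as a map on $\M$.

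\begin{theorem}\label{thm:precise}
Let $\cC$ be a chamber such that $\M$ is nonempty of dimension $d=2g>0$, and let $\bb\in\overline\cC$. Then $\M$ is connected and $H_{1,\bb}$ is proper. Its image $\cH$ is an affine space of dimension $g$; for $d=2$ one may first have to extract a root of the characteristic polynomials. Choose an origin in $\cH$. There is a homotopy equivalence $\chi\colon|\cD|\to\cH\setminus\{0\}$ such that, outside a compact subset of $\M$, the maps $H_{1,\bb}$ and $\chi\circ S$ to $\cH\setminus\{0\}$ are homotopic.
\end{theorem}

\begin{example}\label{ex:E6}
In \cite{ES} there are three punctures on the sphere, $q_i=0$, $m_i=1$ and $\bb=0$, and the eigenvalues are the cube roots of unity. These parameters are not generic, but the multiplicities are coprime. Local systems of rank at most $2$ on this surface are rigid, so $\MB(0)$ has finitely many reducible points. Hence $\M\to\MB(0)$ is an isomorphism near infinity, and Theorem~\ref{thm:precise} applies to $\MB(0)$ itself.
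\end{example}

From now on $\cC$ and $\M$ are as in Theorem~\ref{thm:precise}. Weights range over a bounded set. The constants $C,\epsilon>0$ may change from line to line, but never depend on $t$ or $\bb$.

\subsection{Spectral curves}\label{sec:spectral}

Call $\bb\in\cC$ \emph{regular} if the $b_i$, $i\in I_P$, are distinct for each $P$, and the only integer vectors $0\leq\mm'\leq\mm$ of degree $0$ are proportional to $\mm$. This excludes finitely many hyperplanes. Let $\rho\in\C^I$ satisfy $\sum r_im_i\rho_i=0$ and have regular real part. Write the Liouville form as $\lambda=y\,dz/z$ near a puncture, and put $y_\nu=z\,dq_\nu/dz+\rho_\nu$.

For each $i$, glue to $T^*X^\circ$ a chart with coordinates $(z^{1/r_i},u)$, where $y=y_i+z^{1/r_i}u$. This adds one affine line $L_i$. We get a smooth surface $Y_\rho$ on which $d\lambda$ is a symplectic form. The Higgs bundles of Theorem~\ref{thm:NAH} are exactly the direct images of the stable pure one-dimensional sheaves on $Y_\rho$ with a fixed Euler characteristic and with compact support $\Sigma$ satisfying $\Sigma\cdot L_i=m_i$. Indeed, the eigenvalues of $\Phi$ split the bundle into blocks near $P$, and the residue on the $i$-th block is scalar precisely when $u$ acts on it. This is the spectral correspondence of \cite[\S8.3]{KS}; see also \cite{Sz17,DDP}. By Mukai's formula~\cite{Muk},
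\begin{equation}\label{eq:Mukai}
d=2+\Sigma\cdot\Sigma .
\end{equation}

Let $\A(\mm',\rho)$ be the set of compact curves in $Y_\rho$ with $\Sigma\cdot L_i=m'_i$. Such a curve is a monic polynomial $p$ having $m_\nu'$ roots $y_\nu+O(z^{1/r_\nu})$ for every $\nu$. Expand
\begin{equation}\label{eq:partial}
\frac{p}{\prod_\nu(y-y_\nu)^{m'_\nu}}=1+\sum_{\nu,j}\frac{p_{\nu j}(z)}{(y-y_\nu)^j}.
\end{equation}
By Cauchy's estimates and Rouch\'e's theorem, the condition on the roots says that $p_{\nu j}=O(z^{j/r_\nu})$. Thus $\A(\mm',\rho)$ is an affine space, possibly empty.

By the residue theorem and regularity, the vector $\mm'$ of an irreducible component of $\Sigma$ is proportional to $\mm$. Since $H_2(T^*X^\circ)=0$, the class of a compact curve is determined by $\mm'$. So curves with vectors $\kappa\mm$ and $\kappa'\mm$ have intersection number $\kappa\kappa'(d-2)$.

\subsection{Standard estimates}

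We use three facts about a harmonic bundle with flat connection $\nabla$; see \cite{Sim90} and \cite[\S2]{Moc16}.
\begin{enumerate}
\item[(H1)] If $v$ is a flat section, then $\log|v|$ is subharmonic.
\item[(H2)] If $A$ is a holomorphic endomorphism commuting with $\theta$, then $\Delta|A|^2$ is a positive constant times $|\nabla A|^2=|\partial_hA|^2+|[\theta^\dagger,A]|^2$.
\item[(H3)] If the eigenvalues of $\theta$ are bounded by $L\geq1$ on a disc, then $|\theta|\leq CL$ on a smaller disc.
\end{enumerate}
We also use a consequence of Gaussian elimination with complete pivoting.
\begin{enumerate}
\item[(P)] The rows and columns of an invertible matrix can be ordered so that, for every $j$, the leading $j\times j$ minor is the largest $j\times j$ minor up to a factor depending only on the size. Over a non-archimedean field this factor is $1$.
\end{enumerate}

\section{Description of the Betti moduli space}\label{sec:Betti}

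\subsection{Presentations}

Fix a finite cover $(U_\alpha)$ of $X^\circ$ by relatively compact discs and by narrow sectors at the punctures, with contractible intersections. We ask that each sector contain at most one Stokes direction, and that the closed overlap of two sectors contain none. A \emph{presentation} of $V$ is the cocycle $G=(G_{\alpha\beta})$ given by flat frames on the $U_\alpha$. On a sector the frame must be the image of a fixed frame of $V^0$ under a splitting. Presentations form an affine variety $\cR$. Its $\bb$-semistable locus is open and maps onto $\MB(\bb)$. For $\bb\in\cC$ this map is smooth, and its geometric fibers are the isomorphism classes.

Let $\|G\|$ be the largest absolute value of an entry. Embed $\MB(0)$ in some $\C^N$ and let $\varpi\colon\M\to\C^N$ be the resulting proper map. Put $\|x\|=\max(1,|\varpi_1(x)|,\dots,|\varpi_N(x)|)$. The $\varpi_j$ are polynomials on $\cR$, so $\|x\|\leq C\|G\|^C$ for every presentation $G$ of $x$. Conversely, $x$ has a presentation with $\|G\|\leq C\|x\|^C$. Indeed, $\sup_{\|x\|\leq R}\inf_G\|G\|$ is finite by properness and the existence of local sections, and it is a semialgebraic function of $R$.

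\subsection{The symplectic form}\label{sec:form}

Let $V$ be a point of $\M$ over an algebraically closed field $K$. A $\C$-derivation $\xi$ of $K$ defines a tangent vector at $V$. A \emph{lift} of $\xi$ over an open set is an additive endomorphism of $V$ that satisfies the Leibniz rule. Consider a cover by discs and sectors, with lifts $\xi_\alpha$. On the sectors at a puncture we require that $\xi_\alpha=\sigma_\alpha\xi^0\sigma_\alpha^{-1}$, where the $\sigma_\alpha$ are splittings and $\xi^0$ is a single lift to $V^0\otimes K$ preserving the $V_i^0$. Then $\xi_{\alpha\beta}=\xi_\beta-\xi_\alpha$ is a cocycle in $\operatorname{End}V$, decaying on overlaps of sectors. The Goldman form is the cup product
\begin{equation}\label{eq:omega}
\omega(\xi,\eta)=\bigl[\operatorname{tr}(\xi_{\alpha\beta}\,\eta_{\beta\gamma})\bigr]\in H^2_c(X^\circ,K)=K .
\end{equation}
It is independent of the lifts, and it is an algebraic $2$-form on $\M$. It is nondegenerate by Poincar\'e duality for Stokes local systems \cite{Sab13}. Note that~\eqref{eq:omega} is an integer combination of values of the cocycle.

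\begin{lemma}\label{lem:semismall}
The map $\varpi$ is generically finite on every component, and $H^j(\M,\Q)=0$ for $j>d$.
\end{lemma}

\begin{proof}
Let $V$ be the geometric generic point of a component, with field $K$. Let $K_0\subset K$ be the algebraic closure of the field generated by the $\varpi_j$. The Jordan--H\"older factors of $V$ are defined over $K_0$. Choose lifts that preserve a Jordan--H\"older filtration. Then~\eqref{eq:omega} is the sum of the corresponding expressions for the factors. If $\xi$ vanishes on $K_0$, it lifts globally to each factor, so $\omega(\xi,\cdot)=0$ and $\xi=0$. Hence $K=K_0$.

So $\M$ is a symplectic resolution of an affine variety. Such a resolution is semismall~\cite{Kal}, and Artin vanishing gives the second claim.
\end{proof}

\subsection{The compactifying divisor and Simpson's map}\label{sec:hybrid}

Take a smooth projective compactification $\overline\M$ on which $\varpi$ extends to a morphism to $\mathbb P^N$. We may assume that $D_B=\overline\M\setminus\M=\sum D_j$ has simple normal crossings and connected intersections. Let $\cD$ be its dual complex. Up to homotopy, $\cD$ and the map $S$ below do not depend on these choices \cite{Thu,MMS}.

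Let $s_j$ be the canonical section of $\mathcal O(D_j)$, with a smooth metric scaled so that the tubes $\{|s_j|<1\}$ have nerve $\cD$. Put
\[
\Log=\bigl(\max(0,-\log|s_j|)\bigr)_j\colon\M\to\operatorname{Cone}(\cD).
\]
\emph{Simpson's map} $S$ is $\Log$ divided by the sum of its coordinates. It is a partition of unity subordinate to the tubes.

Let $\Man$ be the Berkovich space of $\M$ over the trivially valued field $\C$. The \emph{hybrid space} is $\Mhyb=\M\times(0,1]\sqcup\Man\times\{0\}$. It has the weakest topology in which Zariski open sets are open, and in which $t$ and the functions $|f|$ are continuous. Here $|f|$ means $|f(x)|^t$ at $(x,t)$, for a local regular function $f$. We use the following facts \cite{Jon,BJ,Thu}.
\begin{enumerate}
\item[(B1)] $\Mhyb$ is locally compact Hausdorff, and $\M\times(0,1]$ is dense in it. The function $t\log\|x\|$ extends to a continuous proper function $\ell$ on $\Mhyb$.
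\item[(B2)] $\operatorname{Cone}(\cD)$ is embedded in $\Man$ as the closed set of monomial valuations. On it $\ell$ is linear on each cone and positive away from the apex. The map $t\Log$ extends continuously to $\Mhyb$.
\item[(B3)] On $\Man$ this extension is a strong deformation retraction onto $\operatorname{Cone}(\cD)$, through a homotopy preserving its fibers, and hence preserving $\ell$.
\end{enumerate}

\section{Asymptotic analysis of the non-abelian Hodge correspondence}\label{sec:Dol}

\subsection{Analysis away from the ramification divisor}

The next lemma is Mochizuki's asymptotic decoupling~\cite{Moc16}, in a form that allows multiple eigenvalues.

\begin{lemma}\label{lem:local}
Consider a family of harmonic metrics $h$ on a disc, and numbers $s\to0^+$. Suppose that the characteristic polynomial of $\Phi=s\,h^{-1}\partial h$ converges uniformly. Suppose that the roots $\lambda_1,\dots,\lambda_n$ of the limit are holomorphic, and that any two are either identical or nowhere equal. Let $\phi_j$ be the primitive of $\re\lambda_j$ vanishing at the center. Then on a smaller disc there are flat frames $(e_j)$ such that, uniformly in $z$ and $(x_j)$,
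\[
s\log\Bigl|\sum x_je_j\Bigr|_h=\max_j\bigl(s\log|x_j|+\phi_j(z)\bigr)+o(1).
\]
\end{lemma}

\begin{proof}
We shrink the disc freely. By (H3), $\Phi$ is bounded. For each distinct root $\lambda$, let $\pi=\pi_\lambda$ be the spectral projection for the eigenvalues near $\lambda$. It is a polynomial in $\Phi$ with bounded coefficients, so
\[
|\pi-\pi^\dagger|\leq|[\pi^\dagger,\pi]|\leq C|[\Phi^\dagger,\pi]|.
\]
By (H2), the bounded function $u=|\pi-\pi^\dagger|^2=2|\pi|^2-2\operatorname{rk}\pi$ satisfies $\Delta u\geq\epsilon s^{-2}u$. The maximum principle gives $u\leq Ce^{-\epsilon/s}$. Integrating (H2) against a cut-off function gives $\int|\nabla\pi|^2\leq Ce^{-\epsilon/s}$. Elliptic regularity on discs of radius $s$ shows that $|\nabla\pi|$ is $Cs^{-2}$-Lipschitz. Therefore $|\nabla\pi|\leq Ce^{-\epsilon/s}$ pointwise.

Put $A=\Phi-\sum\lambda\pi_\lambda$. It is bounded and its eigenvalues tend to $0$. By (H2), $\int|[\Phi^\dagger,A]|^2\leq Cs^2$. Since $\pi-\pi^\dagger\to0$, it follows that $[A^\dagger,A]\to0$ in $L^2$. A normal nilpotent matrix is zero, so $A\to0$ in $L^2$. As $|A|^2$ is subharmonic, $A\to0$ uniformly.

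The connection $\nabla'=\sum\pi_\lambda\nabla\pi_\lambda$ differs from $\nabla$ by $O(e^{-\epsilon/s})$. A $\nabla'$-parallel vector $v\in\operatorname{im}\pi_\lambda$ along a radius satisfies $s\,d\log|v|=\re\lambda+o(1)$. Along a radius of length $\delta$, the two transport maps $\Pi,\Pi'$ and their inverses have norm at most $e^{C\delta/s}$. Duhamel's formula gives $\Pi\Pi'^{-1}\to\id$ if $\delta$ is small. It remains to take for $(e_j)$ orthonormal bases of the spaces $\operatorname{im}\pi_\lambda$ at the center.
\end{proof}

\subsection{Near the punctures}

In this subsection $\bb\in\cC$, and $h$ is the metric of Theorem~\ref{thm:NAH}. A presentation defines a harmonic metric $k_\alpha$ on each chart. It is the model metric on a sector, and the constant metric making the frame orthonormal on a disc.

\begin{lemma}\label{lem:max}
Suppose $\|G\|\leq e^{L/t}$. Let $f_\alpha$ be the logarithm of the Hilbert--Schmidt norm of $\Lambda^j\id$, viewed either from $k_\alpha$ to $h$ or from $h$ to $k_\alpha$. There are $r_1,C$, depending only on $L$, such that $|f_\alpha-f_\beta|\leq C/t$ on overlaps and, at each puncture,
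\[
\max_\alpha\sup_{|z|\leq r_1}f_\alpha\leq\max_\alpha\sup_{|z|=r_1}f_\alpha+C.
\]
\end{lemma}

\begin{proof}
The first estimate is clear on compact sets. On an overlap of two sectors, the splittings differ by a decaying endomorphism. Its norm in the model metric is at most $C\exp\bigl((C-\epsilon|z|^{-\epsilon})/t\bigr)$. So for $|z|\leq r_1$ we have $|f_\alpha-f_\beta|<|z|$.

Choose angular cut-off functions $\chi_\alpha$ that vanish near the edges of the sectors, with $\max\chi_\alpha=1$. By (H1), the function
\[
\max_\alpha\bigl(f_\alpha+|z|\chi_\alpha\bigr)+C|z|
\]
is subharmonic on the punctured disc if $C$ is large. It is bounded by Theorem~\ref{thm:NAH}, so the maximum principle applies.
\end{proof}

\begin{prop}\label{prop:uniform}
For every $L$ there is $C$ such that the following hold for all $x\in\M$ and $0<t\leq1$.
\begin{enumerate}
\item[(a)] If $t\log\|x\|\leq L$, then $|H_{t,\bb}(x)|\leq C$.
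\item[(b)] If $|H_{t,\bb}(x)|\leq L$, then $x$ has a presentation with $\|G\|\leq e^{C/t}$ and $e^{-C/t}k_\alpha\leq h\leq e^{C/t}k_\alpha$ on every chart. In particular $t\log\|x\|\leq C$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Choose presentations with $\|G\|\leq e^{C/t}$. If (a) fails, there are a sequence of examples and numbers $s$ with $s/t\to0$ such that the characteristic polynomials of $s\,h^{-1}\partial h$ converge to a polynomial whose roots $\lambda_j$ are not all zero.

Fix $j$ and take $f_\alpha$ from $k_\alpha$ to $h$. By (H3), the functions $s(f_\alpha-\max_\beta\sup f_\beta)$ are uniformly Lipschitz on compact sets. By Lemma~\ref{lem:max} and (H1), a subsequence converges to a subharmonic function on $X^\circ$ that attains its maximum $0$. So the limit is identically $0$.

Apply Lemma~\ref{lem:local} near a general point of a disc chart. Let $Q$ be the matrix of the frame of the presentation in the frame $(e_l)$. Then
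\[
sf_\alpha=\max_{|J|=|J'|=j}\Bigl(s\log|\det Q_{JJ'}|+\sum_{l\in J}\phi_l\Bigr)+o(1).
\]
By (P), we may pass to a subsequence and reorder so that, for every $j$, the maximum at the center is attained up to $o(1)$ with $J=\{1,\dots,j\}$. Hence the harmonic function $\phi_1+\dots+\phi_j$ is at most $0$ and vanishes at the center. So all $\phi_l$ vanish, a contradiction.

(b) \emph{Step 1: the spectral projections.} Use the expansion~\eqref{eq:partial} with the roots grouped by $q$ and with $y_\nu$ replaced by $z\,dq/dz$. Its coefficients are bounded near $z=0$ and depend affinely on the polynomial, so they are uniformly bounded. Thus the estimate $dq+O(dz/z)$ for the eigenvalues is uniform, and the $\pi_q$ are defined for $|z|\leq r_0$ with $r_0$ uniform.

By (H3), the $\pi_q$ and $A=(\Phi-\sum dq\,\pi_q)\,z/dz$ are uniformly bounded on $|z|=r_0$. The functions $u=\sum|\pi_q|^2$ and $|A|^2$ are subharmonic by (H2), and bounded by Theorem~\ref{thm:NAH}. So they are uniformly bounded for $|z|\leq r_0$. Jensen's formula for $u$ now gives
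\begin{equation}\label{eq:L2}
\int_{|z|<r}\sum_q|\nabla\pi_q|^2\leq\frac{C}{\log(r_0/r)}.
\end{equation}

\emph{Step 2: the Stokes filtrations.} We use the flat metric of the coordinate $\zeta=-\log z$. Fix a sector, and let $\vartheta_0$ be its Stokes direction, or any direction if it has none. From a point with $|z|=r$ and argument $\vartheta_0$ draw two paths $\gamma_\pm$. Each runs along a segment making a small angle $\delta$ with the inward radial direction until it reaches the argument $\vartheta_0\pm\delta$, and then runs radially to the puncture.

The leading term of $q'-q$ is a multiple of $e^{\kappa\zeta}$ with $\kappa>0$. Along $\gamma_\pm$, the phase of its derivative is displaced from its radial value at $\vartheta_0$ by a small nonzero amount of fixed sign. Hence the derivatives of the functions $\re q$ are ordered along all of $\gamma_\pm$ in the same way as the $q$ are ordered on the corresponding side of $\vartheta_0$. Their gaps exceed any given $\Gamma$ if $r$ is small. All this survives a small rotation of both paths. Put $f=\sum|\nabla\pi_q|$. Given $\eta>0$, by~\eqref{eq:L2} and Fubini's theorem we can fix a uniform $r$ and choose the rotation so that $\int_{\gamma_\pm}f^2\leq\eta^2$.

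Let $v\neq0$ be a flat section in the step $F_q^\pm$ of the Stokes filtration on one side. Put $u_+^2=\sum_{q'>q}|\pi_{q'}v|^2$ and $u_-^2=\sum_{q'\leq q}|\pi_{q'}v|^2$. Differentiating in arc length $\tau$ along the path, we get
\[
\dot u_+\geq t^{-1}(\re\dot q+\Gamma-C)u_+-Cf|v|,\qquad
\dot u_-\leq t^{-1}(\re\dot q+C)u_-+Cf|v| .
\]
For large $\Gamma$, the angle $\varphi=\arctan(u_+/u_-)$ therefore satisfies $\dot\varphi\geq\sin\varphi\cos\varphi-Cf$. On an interval of length $T$ we have $\int f\leq\eta\sqrt T\leq\eta(1+T)$. So for a large constant $C'$ and small $\eta$, the angle $\varphi$ cannot descend from $2C'\eta$ to $C'\eta$.

If $\varphi(0)\geq2C'\eta$, then $\varphi\geq C'\eta$ forever, and the first inequality gives
\[
\log|v|\geq t^{-1}\bigl(\re q+(\Gamma-C)\tau\bigr)-O(1+\sqrt\tau).
\]
But $\log|v|\leq t^{-1}(\re q+C\tau)+O(1)$ by Theorem~\ref{thm:NAH}. This is a contradiction for large $\Gamma$. Thus, at the common starting point, $F_q^\pm$ is $O(\eta)$-close to the sum of the corresponding spaces $\operatorname{im}\pi_{q'}$, which has the same dimension.

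\emph{Step 3: the presentation.} The filtrations $F^+$ and $F^-$ have a common splitting. So $F_q^+\cap F_q^-$ has the same dimension as the sum of the $\operatorname{im}\pi_{q'}$ with $q'\leq q$ on both sides, and it is $O(\eta)$-close to that sum. It therefore contains a subspace close to $\operatorname{im}\pi_q$. For small $\eta$ these subspaces define a splitting on the sector, with uniformly bounded projections at the starting point.

By (H3), parallel transport along paths of bounded length in a fixed compact set has norm at most $e^{C/t}$. So at radius $r$ the norms induced on $V^0_q$ by adjacent sectors agree up to $e^{C/t}$, and the monodromy of $V^0$ has norm at most $e^{C/t}$. The same bound holds for the projections of $V_q^0$ onto the $V^0_\nu$, which are fixed polynomials in a power of the monodromy. Compose all splittings with an automorphism of $V^0$ that makes the frame of one summand of each $V_i^0$ orthonormal at one point. On the disc charts take frames that are orthonormal at one point. Then $\|G\|\leq e^{C/t}$, and $h$ agrees with $k_\alpha$ up to $e^{C/t}$ on any fixed compact set. Lemma~\ref{lem:max} with $j=1$, used in both directions, extends this to the punctures.
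\end{proof}

\begin{corollary}\label{cor:cont}
The map $(x,t,\bb)\mapsto(H_{t,\bb}(x),t,\bb)$ on $\M\times(0,1]\times\overline\cC$ is continuous and proper.
\end{corollary}

\begin{proof}
Let $(x',t',\bb')\to(x,t,\bb)$ with $\bb'\in\cC$. By Proposition~\ref{prop:uniform} and elliptic regularity, a subsequence of the presentations and metrics in (b) converges. The limit is a presentation with a harmonic metric mutually bounded with the model. By Theorem~\ref{thm:NAH} it is $\bb$-polystable. By continuity of the quotient map, it represents the image of $x$ in $\MB(\bb)$. So $H_{t',\bb'}(x')\to H_{t,\bb}(x)$. Since $\cC$ is dense in $\overline\cC$, this proves continuity. Properness follows from (b).
\end{proof}

\subsection{The Hitchin base}

\begin{prop}\label{prop:base}
Let $\bb$ be regular and $\rho=\bb+\sqrt{-1}\,t\gamma$. There is a unique $\mu\geq1$ such that $\A(\mm/\mu,\rho)$ has dimension $g$ and its general member is a smooth connected curve of genus $g$. If $d>2$, then $\mu=1$. The image of $H_{t,\bb}$ consists of the $\mu$-th powers of the members of this space. The variety $\M$ is connected. All fibers are connected of dimension $g$, and the general fiber is Lagrangian.
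\end{prop}

\begin{proof}
A fiber is a compact analytic subset of the K\"ahler manifold $(\M,\mathsf I)$. By Lemma~\ref{lem:semismall}, its dimension is at most $g$. So each component of $\M$ has an image of dimension at least $g$.

Consider a family of distinct integral curves in $Y_\rho$. At a general member $\Sigma$, contraction with $d\lambda$ embeds the tangent space of the family in the space of holomorphic $1$-forms on the normalization. The family thus has dimension at most $1+\frac12\Sigma^2$, and equality forces $\Sigma$ to be smooth.

Let $d>2$. Consider curves with distinct components $\Sigma_1,\dots,\Sigma_l$, with vectors $\kappa_j\mm$. They form a family of dimension at most $l+(g-1)\sum\kappa_j^2$. If $l=1$ and the curve is not reduced, this is less than $g$. If $l\geq2$, note that the $\Sigma_j^2$ are positive and even, so $\Sigma_j\cdot\Sigma_{j'}=(\Sigma_j^2\Sigma_{j'}^2)^{1/2}\geq2$. Hence
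\[
(g-1)\Bigl(1-\sum\kappa_j^2\Bigr)\geq\sum_{j<j'}\Sigma_j\cdot\Sigma_{j'}>l-1,
\]
and the dimension is again less than $g$. So $\A(\mm,\rho)$ has an integral member. It therefore has dimension $g$ and a smooth general member, and each component of $\M$ maps onto it. The fiber over a smooth curve is a component of its Picard variety. It is Lagrangian, since a deformation of the spectral line bundle is represented by a variation of the $\bar\partial$-operator alone.

Let $d=2$. Distinct integral curves are then disjoint, so a stable sheaf is supported on a multiple of one of them. Hence some $\A(\mm/\mu,\rho)$ is a pencil whose general member is a smooth curve of genus one. The pencil covers a dense open subset of $Y_\rho$, so every moving integral curve belongs to it, and $\mu$ is unique. Near a general member, the parameter of the pencil is a holomorphic function, and it acts on a stable sheaf by a scalar. The fiber is thus the moduli space of stable bundles of rank $\mu$ and fixed degree on an elliptic curve, which is connected~\cite{At}.

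In both cases every component maps onto the base and the general fiber is connected. So $\M$ is connected, and by Stein factorization all fibers are connected.
\end{proof}

The properties of $\A(\mm/\mu,\rho)$ in the proposition are constructible in $\rho$, and the points $\bb+\sqrt{-1}\gamma$ with $\bb$ regular are Zariski dense in the space of residues. So a single $\mu$ works on a dense Zariski open set $\mathcal U$ of residues, over which these affine spaces form a bundle. By continuity, every $H_{t,\bb}(x)$ is a $\mu$-th power. From now on $H_{t,\bb}$ denotes its monic $\mu$-th root.

By Corollary~\ref{cor:cont}, the image $\cH_{t,\bb}$ is the limit of the images at nearby parameters. Hence for all $t>0$ and $\bb\in\overline\cC$ these images form a continuous family of affine spaces of dimension $g$.

Fix a regular weight $\bb^0\in\mathcal U$ and write $H_t=H_{t,\bb^0}$. As $t\to0$, the spaces $\cH_{t,\bb^0}$ converge to $\cH_0=\A(\mm/\mu,\bb^0)$. We identify all these spaces with $\C^g$ by a continuous family of affine isomorphisms. We do the same along the segment from $(1,\bb^0)$ to the parameter $(1,\bb)$ of Theorem~\ref{thm:precise}.

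\section{Asymptotic analysis of the Riemann--Hilbert correspondence}\label{sec:RH}

In this section the weight is $\bb^0$, and we write $b_\nu$ for its entries. For $a\in\cH_0$, the \emph{roots} of $a$ are the $n$ local branches of $\lambda$ on the curve $a^\mu$. Let $Z_a\subset X^\circ$ be the finite set where distinct roots meet. Near a puncture, each root has the form $d(q_\nu+b_\nu\log z+\beta)$, where $\beta$ is a convergent Puiseux series vanishing at $0$. We say that this root has \emph{type} $\nu$.

\subsection{The limit of the harmonic metric}

\begin{defn}
Let $V$ be a Stokes local system over a non-archimedean extension $K$ of the trivially valued field $\C$. A \emph{harmonic norm} with spectral curve $a$ is a family of ultrametric norms on $V$ over $X^\circ\setminus Z_a$ with two properties.
\begin{enumerate}
\item[(N1)] Locally there is a flat frame $(e_j)$, orthogonal at every point, such that $d\log\|e_j\|=\re\lambda_j$, where $\lambda_1,\dots,\lambda_n$ are the roots.
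\item[(N2)] On small sectors, $\log\|\sigma(v)\|=\max_\nu\bigl(\log|v_\nu|+\re q_\nu+b_\nu\log|z|\bigr)+O(1)$, uniformly in $v$.
\end{enumerate}
\end{defn}

The distance between two norms is the supremum of the absolute value of the logarithm of their ratio. By (N1) a harmonic norm is locally Lipschitz, also near $Z_a$, so it extends continuously over $Z_a$. For two norms with given orthogonal bases, the distance is computed from the entries of the transition matrix and its inverse. Harmonic norms therefore extend to any valued field containing $K$.

\begin{lemma}\label{lem:unique}
If $V$ has a harmonic norm, then it is semistable. Any two harmonic norms on $V$ have the same spectral curve.
\end{lemma}

\begin{proof}
Let $W$ be a subobject of rank $j$, and let $v$ be a flat generator of $\Lambda^jW$. By (N1), $\log\|v\|$ is locally a maximum of harmonic functions. It is well defined up to additive constants, so its Laplacian is a positive measure on $X^\circ$. By (N2) and Green's formula, the mass of this measure is $-2\pi\deg W$. Hence $\deg W\leq0$.

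Given two harmonic norms, let $f_j$ be the logarithm of the operator norm of $\Lambda^j\id$ from the second to the first. Locally
\[
f_j=\max_{J,J'}\Bigl(\log|\det Q_{JJ'}|+\sum_{l\in J}\log\|e_l\|-\sum_{l\in J'}\log\|e'_l\|'\Bigr),
\]
where $Q$ is the transition matrix. So $f_j$ is subharmonic. It is bounded by (N2), and therefore constant. Extend the field so that both frames can be made orthonormal at a given general point. By (P) we can reorder them so that, for every $j$, the maximum at this point is attained by $J=J'=\{1,\dots,j\}$. That term is harmonic and has a local maximum, so it is constant. Hence $\lambda_j=\lambda_j'$ for all $j$.
\end{proof}

\begin{prop}\label{prop:limit}
The maps $H_t$ extend to a continuous proper map $H\colon\Mhyb\to\C^g$. Write $H_0$ for its restriction to $\Man$. Every $w\in\Man$ is represented by a Stokes local system that carries a harmonic norm with spectral curve $H_0(w)$.
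\end{prop}

\begin{proof}
Let $(x_l,t_l)\to w$ along an ultrafilter. By Proposition~\ref{prop:uniform}(a), $H_{t_l}(x_l)$ has a limit $a\in\cH_0$. Let $K$ be the field of complex families $(f_l)$ with $|f|:=\lim|f_l|^{t_l}<\infty$, modulo those with $|f|=0$. The presentations of Proposition~\ref{prop:uniform}(b) define a point $V$ of $\cR(K)$. Put $\|v\|=\lim|v_l|_{h_l}^{t_l}$. Lemma~\ref{lem:local} gives (N1), and Proposition~\ref{prop:uniform}(b) gives (N2). By Lemma~\ref{lem:unique}, $V$ is geometrically semistable. It thus defines a $K$-point of $\M$, which represents $w$ by continuity of the quotient map.

Two valued fields representing $w$ embed in a common algebraically closed valued field, over which the two Stokes local systems become isomorphic. By Lemma~\ref{lem:unique}, $a$ depends only on $w$. So $H_t(x)$ has a limit at every point of $\Man$, and the resulting extension is continuous. It is proper by Proposition~\ref{prop:uniform}(b) and (B1).
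\end{proof}

Every such valued field embeds over $\C$ in a Hahn field $\Bbbk((T^\R))$, with $\Bbbk\supset\C$ algebraically closed~\cite{Po}. From now on $K$ is such a field, normalized by $\log|T^\gamma|=\gamma$. It is spherically complete, so any two norms on $K^n$ have a common orthogonal basis~\cite{BE}. For endomorphisms, we write $A\equiv A'$ at a point if $A-A'$ has norm less than $1$ there.

For $z\notin Z_a$ and a root $\lambda$, let $\pi_\lambda$ be the projection onto the span of the $e_j$ with $\lambda_j=\lambda$. It is well defined modulo $\equiv$. Indeed, for two frames as in (N1), we have $|Q_{jl}|\,\|e_j\|\leq\|e_l'\|$ on an open set, and the maximum principle makes this strict unless $\lambda_j=\lambda_l'$.

\subsection{Non-critical paths}

\begin{lemma}\label{lem:path}
Let $\gamma$ be a compact smooth arc in $X^\circ\setminus Z_a$. Suppose that the roots along $\gamma$ are divided into numbered groups, so that $\re\lambda(\dot\gamma)<\re\lambda'(\dot\gamma)$ whenever $\lambda$ lies in an earlier group than $\lambda'$. Then there is a flat decomposition $V=\bigoplus W_j$ along $\gamma$ whose $j$-th projection is, at every point, congruent to the sum of the $\pi_\lambda$ in the $j$-th group.
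\end{lemma}

\begin{proof}
For such a decomposition and $v\in W_j$, the one-sided derivatives of $\log\|v\|$ are among the $\re\lambda(\dot\gamma)$ in the $j$-th group. So the norm of a flat map $W_j\to W_{>j}$ increases along $\gamma$, and that of a flat map $W_j\to W_{<j}$ decreases.

The lemma holds on short arcs by (N1). Suppose that $(W_j)$ works up to a point $z$, and $(W_j')$ works from $z$ on. The two decompositions are congruent at $z$. Therefore $W''_j=W_{\geq j}\cap W'_{\leq j}$ is the graph of a map $W_j\to W_{>j}$, and also the graph of a map $W'_j\to W'_{<j}$, both of norm less than $1$ at $z$. By monotonicity, the first map has norm less than $1$ before $z$, and the second after $z$. So $(W_j'')$ works on the union.
\end{proof}

If each group is a single root, we call $\gamma$ \emph{non-critical}. In that case, given primitives $\phi_\lambda$ of $\re\lambda$, there is a \emph{diagonal frame} along $\gamma$: a flat orthogonal frame with $\log\|e_j\|=\phi_{\lambda_j}$ and $\pi_{\lambda_j}e_j\equiv e_j$. In this frame, the norm of a flat endomorphism is a maximum of monotone functions. So it is largest at an endpoint of $\gamma$.

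\begin{lemma}\label{lem:pole}
On a sufficiently small sector at a puncture, the projection onto $\sigma(V^0_\nu)$ is congruent to the sum of the $\pi_\lambda$ of type $\nu$. In particular, the $\sigma(V^0_\nu)$ are orthogonal, and each satisfies (N1) with the roots of type $\nu$.
\end{lemma}

\begin{proof}
First group the roots by $q$. Work in the coordinate $\zeta=-\log z$, and choose a direction in which the leading terms of all $\re d(q-q')$ are nonzero in the middle of the sector. Each point near the puncture in a narrower sector is the midpoint of a segment in this direction, of fixed length, to which Lemma~\ref{lem:path} applies. We get a decomposition $\bigoplus W_q$.

Let $v\in\sigma(V_q^0)$ have components $v_{q'}\in W_{q'}$. By (N2), the function $\log(\|v_{q'}\|/\|v\|)-\re(q'-q)$ has uniformly bounded oscillation on the segment. The ratio $\|v_{q'}\|/\|v\|$ is at most $1$ at both ends. For $q'\neq q$, the function $\re(q'-q)$ is monotone, and its variation on either half tends to infinity as $z\to0$. So the ratio is less than $1$ at the midpoint. This proves the first claim with $V_q^0$ in place of $V_\nu^0$. Projecting a frame as in (N1) to the $\sigma(V^0_q)$ gives another such frame, so each $\sigma(V_q^0)$ satisfies (N1).

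Now repeat the argument inside $\sigma(V_q^0)$, grouping the roots by type and using radial segments of large fixed length. The functions $(b_\nu-b_{\nu'})\log|z|$ play the role of $\re(q-q')$. They are nonzero because $\bb^0$ is regular.
\end{proof}

Near the puncture, the norm induced on $V_\nu^0$ does not depend on the splitting, since by (N2) a decaying endomorphism has norm tending to $0$. Divide this norm by $\exp(\re q_\nu+b_\nu\log|z|)$. The monodromy $c_i$ has absolute value $1$ in $K$. We thus get a family of \emph{reduced norms} on $K^{m_i}$ over the punctured $z^{1/r_i}$-disc. It satisfies (N1) with roots $d\beta$, where the $\beta$ are Puiseux series vanishing at $0$. This is the same situation as at a point of $Z_a$.

\subsection{Near the ramification divisor}

For a $\Q$-linear map $\delta\colon\R\to\Q$, define a derivation of $K$ by
\[
\xi^\delta\Bigl(\sum a_\gamma T^\gamma\Bigr)=\sum\delta(\gamma)a_\gamma T^\gamma .
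\]
A lift $\tilde\xi$ of $\xi^\delta$ to a normed space is an \emph{Euler lift} if $\|\tilde\xi v-\delta(\log\|v\|)v\|<\|v\|$ for all $v\neq0$. The lift that kills an orthonormal basis is an Euler lift, and any two Euler lifts are congruent.

Given primitives $\phi_\lambda$ of $\re\lambda$, call a lift \emph{standard} at $z\notin Z_a$ if $\tilde\xi+\sum_\lambda\delta(\phi_\lambda(z))\pi_\lambda$ is an Euler lift at $z$. Any two standard lifts are congruent. The lift that kills a diagonal frame is standard wherever that frame is defined, because the vectors $T^{-\phi_{\lambda_j}(z)}e_j$ are orthonormal.

\begin{lemma}\label{lem:branch}
Consider a family of norms on a fixed vector space over a punctured disc. Suppose that it satisfies (N1) with roots $d\beta_j$, where the $\beta_j$ are convergent Puiseux series vanishing at $0$. Take the primitives $\phi_j=\re\beta_j$. Then the norms have a limit at $0$, and an Euler lift $\tilde\xi$ for the limit is standard at all points near $0$.
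\end{lemma}

\begin{proof}
The limit exists since $|d\beta_j|=O(|z|^{\epsilon-1})$. Outside finitely many directions, a short radial segment $(0,z_1]$ is non-critical. We claim that it has a diagonal frame.

Let $(e_j)$ be orthogonal both for the limit norm and for the norm at $z_1$. The relative position of two norms is determined by the norms of the maps $\Lambda^j\id$, so it varies continuously. Using diagonal frames on the segments $[z,z_1]$ with $z\to0$, we can therefore order and scale the $e_j$ so that $\log\|e_j\|=\phi_j$ at $0$ and at $z_1$. Let $\|\cdot\|'$ be the family of norms on $[0,z_1]$ for which $(e_j)$ is orthogonal with $\log\|e_j\|'=\phi_j$. On $[z,z_1]$, the distance between $\|\cdot\|$ and $\|\cdot\|'$ is a maximum of monotone functions. It is thus bounded by its value at $z$, which tends to $0$. So the two families agree. Comparing one-sided derivatives of $\log\|e_j\|$ gives $\pi_{\lambda_j}e_j\equiv e_j$, which proves the claim.

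The lift killing $(e_j)$ is standard along the segment and is an Euler lift at $0$. It is congruent to $\tilde\xi$ at $0$, hence near $0$. So $\tilde\xi$ is standard near $0$ on each such ray.

Now let $\vartheta_0$ be any direction. In the $\zeta$-plane choose a non-radial direction in which the leading terms of all nonzero $\re d(\beta_j-\beta_l)$ do not vanish at $\vartheta_0$. Choose two rays as above, close to $\vartheta_0$ and on opposite sides of it. Near $0$, the segments in the chosen direction that join the two rays are non-critical. On such a segment let $\xi'$ be the lift killing a diagonal frame. Then $\tilde\xi\equiv\xi'$ at both ends, hence along the whole segment. So $\tilde\xi$ is standard between the two rays. Finitely many such sectors cover a punctured neighborhood of $0$.
\end{proof}

\subsection{WKB asymptotics of the symplectic form}

Call a $\C$-derivation $\eta$ of $K$ \emph{bounded} if $|\eta f|\leq|f|$ for all $f$. Examples are the $\xi^\delta$, and the derivations of $\Bbbk$ acting on coefficients. If $a$ is a smooth curve $\Sigma_a$, then $\lambda$ has real residues on it. So $\re\lambda$ defines a class $\per(a)\in H^1(\Sigma_a,\R)$.

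\begin{prop}\label{prop:form}
Let $V\in\M(K)$ have a harmonic norm with spectral curve $a$.
\begin{enumerate}
\item[(a)] $|\omega(\eta,\eta')|\leq1$ for all bounded $\eta,\eta'$.
\item[(b)] There is a countable set $\Gamma_a\subset\R$, depending only on $a$, such that if $\delta(\Gamma_a)=0$, then $|\omega(\xi^\delta,\eta)|<1$ for all bounded $\eta$.
\item[(c)] If $\Sigma_a$ is smooth, then the image of $\omega(\xi^\delta,\xi^{\delta'})$ in $\Bbbk$ is $\mu\int_{\Sigma_a}\delta(\per(a))\cup\delta'(\per(a))$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Around each point of $X^\circ$, lift $\eta$ by killing an orthonormal basis at that point. At a puncture do the same for the limits of the reduced norms, and use Lemma~\ref{lem:pole}. By continuity, on a fine enough cover these lifts increase norms by a factor of at most $e^\epsilon$. Formula~\eqref{eq:omega} gives $|\omega(\eta,\eta')|\leq e^{2\epsilon}$ for every $\epsilon>0$.

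(b) Fix a countable dense set of base points in $X$, containing $Z_a\cup D$. Cover $X$ by finitely many small discs, each with a base point, so that each point of $Z_a\cup D$ is the base point of one disc and lies in the closure of no other. Divide the discs around $D$ into sectors.

On each chart choose primitives $\phi^\alpha_\lambda$ vanishing at the base point. At a puncture require instead that $\phi_\lambda^\alpha-\re q_\nu-b_\nu\log|z|\to0$. By (N1) and Lemmas~\ref{lem:pole} and~\ref{lem:branch}, the cover can be chosen so that there are lifts $\xi_\alpha$ of $\xi^\delta$ as in Section~\ref{sec:form} that are standard throughout their charts, away from $Z_a$. Here we use that multiplying a norm by $e^c$ adds $\delta(c)$ to its Euler lifts. On overlaps we get
\begin{equation}\label{eq:cocycle}
\xi_{\alpha\beta}\equiv\sum_\lambda\delta\bigl(\phi^\alpha_\lambda-\phi_\lambda^\beta\bigr)\,\pi_\lambda .
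\end{equation}

The constants $\phi_\lambda^\alpha-\phi_\lambda^\beta$ are integrals of $\re\lambda$ between points above base points, regularized at the punctures. Let $\Gamma_a$ be the countable set of all such integrals. If $\delta(\Gamma_a)=0$, then $\|\xi_{\alpha\beta}\|<1$ everywhere. This norm tends to $0$ at the punctures. So after shrinking the charts slightly, $\|\xi_{\alpha\beta}\|\leq e^{-\epsilon_0}$ for some $\epsilon_0>0$. Lift $\eta$ on a refinement as in (a), with $\epsilon<\epsilon_0$. Then~\eqref{eq:omega} has absolute value less than $1$.

(c) The constants $\phi^\beta_\lambda-\phi_\lambda^\alpha$ form a \v Cech cocycle on $\Sigma_a$ representing $\pm\per(a)$. Each $\pi_\lambda$ has rank $\mu$. By~\eqref{eq:cocycle}, the reduction of the cocycle in~\eqref{eq:omega} is $\mu$ times the sum over the sheets of the cup product in (c).
\end{proof}

\section{The limiting Hitchin map and proof of the Geometric P=W conjecture}\label{sec:proof}

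\subsection{The fibers of the limiting Hitchin map}

Put $F_a=H_0^{-1}(a)$. This set is compact, and it is nonempty because every $H_t$ is surjective and $H$ is proper. It is also connected. Indeed, let $B$ be a ball around $a$. For small $\epsilon$, the preimage of $B\times(0,\epsilon)$ under $(H,t)$ is connected by Proposition~\ref{prop:base}. It is dense in the preimage of $B\times[0,\epsilon)$. So $F_a$ has a basis of connected neighborhoods.

\begin{lemma}\label{lem:countable}
The form $\omega$ has logarithmic poles along $D_B$. Let $E=\operatorname{div}(\omega^g)+D_B\geq0$. Let $\cD^0\subset\cD$ be the subcomplex spanned by the components not contained in $E$, and put $\Sk=\operatorname{Cone}(\cD^0)\subset\Man$. Then $F_a\cap\Sk$ is countable for every $a$.
\end{lemma}

\begin{proof}
Let $w$ be a monomial valuation centered at the generic point of a stratum. Take local equations of the boundary there, and complete them to a system $z_1,\dots,z_d$ by units that restrict to a transcendence basis on the stratum. The $dz_j/z_j$ form a basis of the logarithmic cotangent space. Represent $w$ over $K$ as in Proposition~\ref{prop:limit}, and let $u_jT^{\gamma_j}$ be the leading term of $z_j$.

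In this basis, the reduction of $\xi^\delta$ is $(\delta(\gamma_j))_j$, and that of a derivation $\partial$ of $\Bbbk$ is $(\partial u_j/u_j)_j$. These vectors span $\Bbbk^d$. To see this, note that a linear form killing the first kind is a $\Bbbk$-combination of a basis $\mathbf n_1,\mathbf n_2,\dots$ of the integer relations among the $\gamma_j$. Since $w$ is monomial, the elements $u^{\mathbf n_1},u^{\mathbf n_2},\dots$ are algebraically independent over $\C$. So the form kills the second kind only if it is zero.

By Proposition~\ref{prop:form}(a), the coefficients of $\omega$ in this basis have absolute value at most $1$. Applied to divisorial valuations, this proves the first claim.

If $w\in\Sk$, its center does not lie in $E$, so the reduction of $\omega$ is nondegenerate. If also $w\in F_a$, then Proposition~\ref{prop:form}(b) shows that $\delta(\Gamma_a)=0$ implies $\delta(\gamma_j)=0$ for all $j$. Hence the weights of $w$ lie in the $\Q$-span of $\Gamma_a$, which is countable.
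\end{proof}

\begin{lemma}\label{lem:generic}
For almost every $a$, the fiber $F_a$ is a single point $w_a$. It lies in a $d$-dimensional cone of $\Sk$.
\end{lemma}

\begin{proof}
At a smooth curve, the tangent space of $\cH_0$ is $H^0(\Sigma_a,K_{\Sigma_a})$, and the derivative of $\per$ takes a holomorphic form to its real part. So $\per$ is a local diffeomorphism to $H^1(\Sigma_a,\R)\cong\R^d$. For almost every $a$, the $d$ periods are thus linearly independent over $\Q$. Then $\delta(\per(a))$ ranges over all of $H^1(\Sigma_a,\Q)$, and the pairing in Proposition~\ref{prop:form}(c) has rank $d$.

Let $w\in F_a$. Near its center in $\overline\M$, take local coordinates in which $D_B=\{z_1\cdots z_l=0\}$. If $|f|\leq1$, then $|\xi^\delta f|<1$. So in the basis $dz_1/z_1,\dots,dz_l/z_l,dz_{l+1},\dots,dz_d$, the reduction of $\xi^\delta$ is
\[
\bigl(\delta(\log|z_1|),\dots,\delta(\log|z_l|),0,\dots,0\bigr).
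\]
For the pairing to have rank $d$, we need $l=d$, the numbers $\log|z_j|$ must be independent over $\Q$, and $\omega$ must be nondegenerate at the center. So $w$ is a monomial valuation at a $d$-fold point of $D_B$ outside $E$. Thus $F_a\subset\Sk$. Being countable, compact and connected, $F_a$ is a point.
\end{proof}

\subsection{A maximum principle}

The next proof uses the fact that the trace of a Hessian along a quaternionic line can be computed in any of the complex structures, as in~\cite{AV}.

\begin{lemma}\label{lem:psh}
Let $f\in\mathcal O(\M)$ and $c\in\R$. The function $u(a)=\max(\log|f(w_a)|,c)$ agrees almost everywhere with a subharmonic function on $\C^g$. If $|f|\leq1$ on $\Sk$, then $f$ is constant.
\end{lemma}

\begin{proof}
Fix a small $t>0$ and a smooth $\mathsf J$-plurisubharmonic function $\varphi$ on $\M$. We claim that $v(a)=\max_{H_t^{-1}(a)}\varphi$ is plurisubharmonic. The map $H_t$ is proper and open by Proposition~\ref{prop:base}, so $v$ is continuous. It is therefore enough to work outside an analytic subset, where $H_t$ is a submersion with Lagrangian fibers.

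If the claim fails, there are a disc in a complex line, a holomorphic polynomial $p$, and $\epsilon>0$, such that $v+\re p+\epsilon|a|^2$ has an interior maximum on the disc. Let $W$ be the preimage of the disc. It is an $\mathsf I$-complex submanifold of dimension $g+1$. The function
\[
\varphi+(\re p+\epsilon|a|^2)\circ H_t
\]
has a local maximum on $W$ at some point $x$. Its $\mathsf I$-Levi form is thus nonpositive on $T_xW$.

The space $T_xW\cap\mathsf JT_xW$ has complex dimension at least $2$, so it contains a quaternionic line $Q$. On $Q$, the traces of the $\mathsf I$-Levi form and of the $\mathsf J$-Levi form agree, since both are the same multiple of the trace of the Riemannian Hessian. For $\varphi$ this trace is nonnegative. For the second summand it is positive, because $Q$ is not tangent to the Lagrangian fiber. This contradiction proves the claim.

Apply the claim to $\log(|f|^2+\epsilon)$ and let $\epsilon\to0$. We find that
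\[
u_t(a)=\max_{H_t^{-1}(a)}\max(t\log|f|,c)
\]
is plurisubharmonic. By Proposition~\ref{prop:limit}, the $u_t$ are locally uniformly bounded, and $u_t(a)\to u(a)$ whenever $F_a$ is a point. So $u_t\to u$ in $L^1_{\mathrm{loc}}$, which gives the first assertion.

If $|f|\leq1$ on $\Sk$, take $c=0$. Then $u=0$, and the submean inequality gives $u_t\to0$ locally uniformly. By density, $|f|\leq1$ on all of $\Man$. So $f$ has no poles on $\overline\M$, and it is constant.
\end{proof}

\subsection{Topology of the compactifying divisor}

\begin{prop}\label{prop:MMP}
There is a projective dlt compactification $(\overline\M{}',D_B')$ of $\M$ with $K_{\overline\M{}'}+D_B'\sim0$ and dual complex $\cD^0$. The inclusion $\cD^0\subset\cD$ is a homotopy equivalence, and $\Sk$ has pure dimension $d$.
\end{prop}

\begin{proof}
We have $K_{\overline\M}+D_B\sim E$. A section of $lE$ is a regular function on $\overline\M\setminus E$, so it has absolute value at most $1$ on $\Sk$. By Lemma~\ref{lem:psh} it is constant. Thus $E$ has Iitaka dimension $0$.

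Let $A$ be the pull-back of the hyperplane at infinity of $\mathbb P^N$. It is base point free, its support is $D_B$, and it is big by Lemma~\ref{lem:semismall}. For general $A'\sim A$, the divisor $D_B-\epsilon A+\epsilon A'$ is a big klt boundary. For such a boundary, a minimal model program with scaling terminates, and a nef adjoint divisor is semiample \cite[Corollaries~1.4.2 and~3.9.2]{BCHM}.

Run the $(K+D_B)$-program first over $\mathbb P^N$. By the bound on lengths of extremal rays, $K+D_B+2dA$ is then nef. Continue with scaling of $A$. On the final model the transform of $E$ is semiample of Iitaka dimension $0$, so it is zero.

Each contracted ray $R$ satisfies $E\cdot R<0$ and $A\cdot R\geq0$. So some boundary component is negative on $R$, and therefore another one is positive on $R$. By \cite[Theorem~19]{dFKX}, a step with such a positive component changes the dual complex by a collapse. The positive component also ensures that the modified locus lies in the new boundary.

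Only curves inside $E$ are contracted, so $\M$ and the strata not contained in $E$ survive. Conversely, the program is an isomorphism at the generic point of each stratum of the final pair, so such a stratum does not come from $E$. Hence the final dual complex is $\cD^0$.

The minimal strata of a dlt pair with trivial log canonical divisor all have the same dimension \cite[Theorem~4.40]{Kol}. By Lemma~\ref{lem:generic}, one of them is a point. So $\Sk$ has pure dimension $d$.
\end{proof}

\begin{prop}\label{prop:homeo}
The map $H_0\colon\Sk\to\cH_0$ is a homeomorphism.
\end{prop}

\begin{proof}
It is proper, and its image is dense by Lemma~\ref{lem:generic}. So it is surjective, and it remains to prove injectivity.

Let $w_1\neq w_2$ lie in $F_a\cap\Sk$. By Lemma~\ref{lem:semismall} and Stein factorization, $\mathcal O(\M)$ generates the function field. So, after exchanging the two points if necessary, there is $f\in\mathcal O(\M)$ with $\log|f(w_1)|<\log|f(w_2)|$. The set $F_a\cap\Sk$ is countable and compact. Hence $\log|f|$ omits on it some interval $[c_1,c_2]$, with $c_1<c_2$, lying between these two values. By properness, the same holds on $H_0^{-1}(B)\cap\Sk$ for a ball $B$ around $a$.

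Both open subsets $\{\log|f|<c_1\}$ and $\{\log|f|>c_2\}$ of $H_0^{-1}(B)\cap\Sk$ contain closed $d$-cells, by Proposition~\ref{prop:MMP}. A map of compact metric spaces with countable fibers does not lower dimension, and a $d$-dimensional subset of $\R^d$ has nonempty interior~\cite{HW}. So both images have positive measure.

Take $c<c_1$ in Lemma~\ref{lem:psh}. On $B$, the function $u$ omits $[c_1,c_2]$ almost everywhere, and takes values on either side of this interval on sets of positive measure. This is impossible, because a subharmonic function belongs to $W^{1,1}_{\mathrm{loc}}$.
\end{proof}

Propositions~\ref{prop:MMP} and~\ref{prop:homeo} prove Theorem~\ref{thm:secondary}.

\subsection{End of the proof}

The assertions of Theorem~\ref{thm:precise} about $\M$ and $\cH$ were proved in Section~\ref{sec:Dol}. Changing the origin does not affect homotopy classes near infinity, so we take as origin of $\C^g$ the image of the apex of $\Sk$. Since $H$ is continuous and proper, there is $R>0$ such that $H\neq0$ on $\{\ell\geq R\}\subset\Mhyb$.

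Identify $|\cD|$ radially with $\operatorname{Cone}(\cD)\cap\{\ell=R\}$, and let $\chi\colon|\cD|\to\C^g\setminus\{0\}$ be the restriction of $H_0$. By Proposition~\ref{prop:homeo}, its restriction to $|\cD^0|$ is a homotopy equivalence. By Proposition~\ref{prop:MMP}, so is $\chi$.

The set $N=\{\ell=R\}\subset\Mhyb$ is compact. Write $N_t$ for its slice at $t$. By (B2), Simpson's map extends continuously to a neighborhood of $N_0$ in $N$. By (B3), the maps $H$ and $\chi\circ S$ from $N_0$ to $\C^g\setminus\{0\}$ are homotopic. The target is open in $\C^g$, so by Tietze's theorem the homotopy extends to a neighborhood of $N_0$. Hence for small $t$ we have
\[
H_t\simeq\chi\circ S\quad\text{on}\quad N_t=\{x\in\M:\log\|x\|=R/t\}.
\]

The function $\|x\|$ is proper and semialgebraic. So for small $t$, the set $N_t$ is a deformation retract of $N^*=\{\log\|x\|\geq R/t\}$, and the homotopy holds on $N^*$. For $t\leq t'\leq1$, the map $H_{t'}$ has no zero on $N^*$, by the choice of $R$. By Corollary~\ref{cor:cont}, if $t$ is small then neither does $H_{1,\bb'}$, for $\bb'$ on the segment from $\bb^0$ to $\bb$. Therefore
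\[
H_{1,\bb}\simeq H_{1,\bb^0}\simeq H_t\simeq\chi\circ S\colon N^*\to\C^g\setminus\{0\}.
\]
A homotopy inverse of $\chi$ gives the bottom arrow of~\eqref{diagram}. This proves Theorem~\ref{thm:precise}, and with it Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{99}\small
\bibitem{AV} S.~Alesker, M.~Verbitsky, Plurisubharmonic functions on hypercomplex manifolds and HKT-geometry, J. Geom. Anal. 16 (2006).
\bibitem{At} M.~F.~Atiyah, Vector bundles over an elliptic curve, Proc. London Math. Soc. 7 (1957).
\bibitem{BB} O.~Biquard, P.~Boalch, Wild non-abelian Hodge theory on curves, Compos. Math. 140 (2004).
\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\bibitem{Boa} P.~Boalch, Geometry and braiding of Stokes data; fission and wild character varieties, Ann. of Math. 179 (2014).
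\bibitem{BY} P.~Boalch, D.~Yamakawa, Twisted wild character varieties, arXiv:1512.08091.
\bibitem{BE} S.~Boucksom, D.~Eriksson, Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry, Adv. Math. 378 (2021).
\bibitem{BJ} S.~Boucksom, M.~Jonsson, Tropical and non-Archimedean limits of degenerating families of volume forms, J. \'Ec. polytech. Math. 4 (2017).
\bibitem{CHM} M.~de Cataldo, T.~Hausel, L.~Migliorini, Topology of Hitchin systems and Hodge theory of character varieties: the case $A_1$, Ann. of Math. 175 (2012).
\bibitem{dFKX} T.~de Fernex, J.~Koll\'ar, C.~Xu, The dual complex of singularities, Adv. Stud. Pure Math. 74 (2017).
\bibitem{DDP} D.-E.~Diaconescu, R.~Donagi, T.~Pantev, BPS states, torus links and wild character varieties, arXiv:1704.07412.
\bibitem{ES} M.~Eper, Sz.~Szab\'o, Asymptotic geometry of non-abelian Hodge theory and Riemann--Hilbert correspondence, rank three $\widetilde E_6$ case, arXiv:2407.20638.
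\bibitem{GW} S.~Gupta, M.~Wolf, Meromorphic quadratic differentials and measured foliations on a Riemann surface, Int. Math. Res. Not. (2019).
\bibitem{HS1} P.~Huang, T.~Su, The geometric P=W conjecture for reductive groups, arXiv:2612.20976.
\bibitem{HS2} P.~Huang, T.~Su, Trace coordinates at infinity and the geometric P=W conjecture, arXiv:2612.26816.
\bibitem{HSun} P.~Huang, H.~Sun, Filtered Stokes $G$-local systems in nonabelian Hodge theory on curves, arXiv:2404.13553.
\bibitem{HM} J.~Hubbard, H.~Masur, Quadratic differentials and foliations, Acta Math. 142 (1979).
\bibitem{HW} W.~Hurewicz, H.~Wallman, Dimension theory, Princeton Univ. Press, 1941.
\bibitem{Jon} M.~Jonsson, Degenerations of amoebae and Berkovich spaces, Math. Ann. 364 (2016).
\bibitem{Kal} D.~Kaledin, Symplectic singularities from the Poisson point of view, J. Reine Angew. Math. 600 (2006).
\bibitem{KNPS} L.~Katzarkov, A.~Noll, P.~Pandit, C.~Simpson, Harmonic maps to buildings and the WKB problem, Comm. Math. Phys. 336 (2015).
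\bibitem{Kol} J.~Koll\'ar, Singularities of the minimal model program, Cambridge Univ. Press, 2013.
\bibitem{KS} M.~Kontsevich, Y.~Soibelman, Wall-crossing structures in Donaldson--Thomas invariants, integrable systems and mirror symmetry, arXiv:1303.3253.
\bibitem{MMS} M.~Mauri, E.~Mazzon, M.~Stevenson, On the geometric P=W conjecture, Selecta Math. 28 (2022).
\bibitem{Moc11} T.~Mochizuki, Wild harmonic bundles and wild pure twistor $D$-modules, Ast\'erisque 340 (2011).
\bibitem{Moc16} T.~Mochizuki, Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces, J. Topol. 9 (2016).
\bibitem{Muk} S.~Mukai, Symplectic structure of the moduli space of sheaves on an abelian or K3 surface, Invent. Math. 77 (1984).
\bibitem{NS} A.~N\'emethi, Sz.~Szab\'o, The geometric P=W conjecture in the Painlev\'e cases via plumbing calculus, Int. Math. Res. Not. (2022).
\bibitem{Po} B.~Poonen, Maximally complete fields, Enseign. Math. 39 (1993).
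\bibitem{Sab} C.~Sabbah, Harmonic metrics and connections with irregular singularities, Ann. Inst. Fourier 49 (1999).
\bibitem{Sab13} C.~Sabbah, Introduction to Stokes structures, Lecture Notes in Math. 2060, Springer, 2013.
\bibitem{Sim90} C.~Simpson, Harmonic bundles on noncompact curves, J. Amer. Math. Soc. 3 (1990).
\bibitem{Sim16} C.~Simpson, The dual boundary complex of the $SL_2$ character variety of a punctured sphere, Ann. Fac. Sci. Toulouse Math. 25 (2016).
\bibitem{Su21} T.~Su, Dual boundary complexes of Betti moduli spaces over the two-sphere with one irregular singularity, arXiv:2109.01645.
\bibitem{Su23} T.~Su, Cell decomposition and dual boundary complexes of character varieties, arXiv:2307.16657.
\bibitem{Sz17} Sz.~Szab\'o, The birational geometry of unramified irregular Higgs bundles on curves, Internat. J. Math. 28 (2017).
\bibitem{Sz21} Sz.~Szab\'o, Perversity equals weight for Painlev\'e spaces, Adv. Math. 383 (2021).
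\bibitem{Thu} A.~Thuillier, G\'eom\'etrie toro\"idale et g\'eom\'etrie analytique non archim\'edienne, Manuscripta Math. 123 (2007).
\end{thebibliography}

\end{document}
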